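\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amssymb}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\id}{\mathrm{id}}

\title[Fundamental groups and sets of mapping degrees]
{Fundamental groups, sets of mapping degrees\\ and the domination order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which sets of integers occur as the set of degrees of maps between two closed oriented manifolds. In each dimension $n\geq4$, they are exactly the recursively enumerable sets containing zero, and a single target manifold suffices for all of them. This solves the realisation problem of Neofytidis, Wang and Wang.

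The same construction shows that every countable partial order occurs inside Gromov's domination order, again in each dimension $n\geq 4$. Both results come from an exact computation of mapping degrees in terms of conjugacy among the powers of one element of a finitely presented group.
\end{abstract}

\maketitle

\section{Introduction}

For closed oriented manifolds $M$ and $N$ of the same dimension, let $D(M,N)\subset\Z$ be the set of degrees of continuous maps $M\longrightarrow N$. If this set contains a non-zero integer, then $M$ is said to {\em dominate} $N$, in symbols $M\geq N$. Gromov proposed domination as a way of ordering manifolds~\cite{Gromov:bounded,Gromov:metric,CarlsonToledo}, and much of the later work locates particular classes within this order. Wang did so for aspherical $3$-manifolds~\cite{Wang}, Carlson and Toledo for K\"ahler manifolds~\cite{CarlsonToledo}, and Gaifullin exhibited maximal classes~\cite{Gaifullin}. Kotschick and L\"oh~\cite{KotschickLoeh} and Neofytidis~\cite{Neo} studied domination by direct products, by following fundamental classes into the homology of fundamental groups. Two general questions lie behind these results: which sets can $D(M,N)$ be, and which orders can domination induce?

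The first question is the {\em realisation problem} of Neofytidis, Wang and Wang~\cite{NWW}. They realised finite arithmetic progressions containing zero and certain finite geometric progressions, and showed by a counting argument that some infinite sets containing zero do not occur. Costoya, Mu\~noz and Viruel~\cite{CMV} then realised every finite set containing zero, already in dimension three; see~\cite{NSTWW1,NSTWW2} for further dimensions. L\"oh and Uschold~\cite{LoehUschold} observed that $D(M,N)$ is always recursively enumerable, which means that some algorithm lists its elements. To the best of our knowledge, the problem has remained open for infinite sets.

\subsection{Summary of results}

We show that in dimensions at least four there is no further restriction on $D(M,N)$ (Theorem \ref{thmA}), and no restriction at all on the countable partial orders induced by domination (Theorem \ref{thmB}). We also realise a large family of sets of self-mapping degrees (Theorem \ref{thmC}).

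The difficulty with infinite sets is that a fixed pair of manifolds must admit maps of unbounded degree, while most degrees are forbidden. The usual source of unbounded degrees is a self-map of the target, as for $S^1\times B$, and it forces $D(M,N)$ to be invariant under multiplication. We keep the pieces $S^1\times B$, with $B$ hyperbolic, but attach them along curves in an auxiliary manifold with fundamental group $K$. A piece attached along $c'$ can then cover a piece attached along $c$ with degree $k$ exactly when $c'$ is conjugate to $c^k$ in $K$ (Theorem \ref{thmD}). Conjugacy, in turn, can be prescribed (Theorem \ref{thmE}).

\subsection{Main theorems}

Manifolds are smooth, closed, connected and oriented unless stated otherwise. We abbreviate ``recursively enumerable'' to ``r.e.''.

\begin{thmx}\label{thmA}
Let $n\geq4$. A set $A\subset\Z$ equals $D(M,N)$ for some $n$-manifolds $M$ and $N$ if and only if $A$ is r.e.\ and contains $0$. Moreover, the target $N$ can be chosen independently of $A$.
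\end{thmx}

Recall that a preorder is a reflexive and transitive relation.

\begin{thmx}\label{thmB}
Let $n\geq4$. For every r.e.\ preorder $\succeq$ on $\N$ there are $n$-manifolds $N_i$, $i\in\N$, such that $N_i\geq N_j$ if and only if $i\succeq j$. Consequently, every countable partially ordered set embeds into the domination order in dimension $n$.
\end{thmx}

\begin{thmx}\label{thmC}
Let $n\geq4$ and let $U$ be an r.e.\ subgroup of $\Q^\times$. If $n=4$, assume that $U$ contains no even integer. Then there is an $n$-manifold $N$ with $D(N,N)=\{0\}\cup(U\cap\Z)$.
\end{thmx}

All three statements follow from one computation, whose input is the following.

\begin{defn}\label{d:congruence}
A {\em congruence} is an equivalence relation $\approx$ on $\Z\setminus\{0\}$ such that $u\approx v$ implies $um\approx vm$ for all $m\neq0$. Let $\bp=(p_1,\dots,p_r)$ and $\bq=(q_1,\dots,q_s)$ be non-empty sequences of non-zero integers. We write $\Delta(\bp,\bq)$ for the set of integers $d$ for which there are disjoint, possibly empty, sets $I_1,\dots,I_s\subset\{1,\dots,r\}$ and non-zero integers $k_j$ such that, for every $i$,
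\[
p_j\approx k_jq_i \ \text{ for all } j\in I_i, \qquad\text{and}\qquad \sum_{j\in I_i}k_j=d.
\]
\end{defn}

\begin{thmx}\label{thmD}
Let $n\geq4$ and let $\approx$ be an r.e.\ congruence. There are $n$-manifolds $N(\bq)$ and simply connected $n$-manifolds $S(\bq)$ such that, for all $\bp$ and $\bq$,
\[
D\bigl(N(\bp)\# S(\bq),\,N(\bq)\bigr)=\Delta(\bp,\bq).
\]
The subset $D(N(\bp),N(\bq))$ contains all odd elements of $\Delta(\bp,\bq)$, and equals $\Delta(\bp,\bq)$ if $n\geq5$.
\end{thmx}

The algebraic ingredient concerns the group $\Lambda=\mathrm{SL}_3(\Z)$ and its element
\[
b=\begin{pmatrix}1&3&10\\0&1&6\\0&0&1\end{pmatrix}.
\]

\begin{thmx}\label{thmE}
For every r.e.\ congruence $\approx$ there is a finitely presented group $K\supset\Lambda$ such that the following are equivalent for non-zero integers $p$ and $q$:
\begin{itemize}
\item[(1)] $p\approx q$;
\item[(2)] $b^p$ is conjugate to $b^q$ in $K$;
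\item[(3)] some homomorphism $\Lambda\longrightarrow K$ sends $b^p$ to $b^q$.
\end{itemize}
\end{thmx}

Condition (2) will produce maps, and condition (3) will obstruct them. Higman embeddings that preserve conjugacy were constructed by Olshanskii and Sapir~\cite{OS}. To obtain (3) as well, we go back to Higman's ``rope trick''~\cite{Higman}.

\subsection{Examples and applications}

\begin{ex}
After adding $0$, each of the following is the set of degrees of maps between two $4$-manifolds: the positive integers, the primes, the Fibonacci numbers, and any infinite arithmetic or geometric progression of integers. The same target serves for all of them.
\end{ex}

Since there are r.e.\ sets that are not decidable, Theorems \ref{thmA} and \ref{thmC} have the following consequence. For its proof, let $U$ be generated by an undecidable r.e.\ set of odd primes.

\begin{cor}
In every dimension $n\geq4$ there is a manifold $N$ for which no algorithm decides whether a given integer is the degree of a self-map of $N$.
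\end{cor}

\begin{rem}
Theorem \ref{thmA} fails for surfaces, whose degree sets are symmetric. We do not determine the infinite degree sets in dimension three. Our manifolds are neither aspherical nor simply connected, and we make no claim about those two classes. Theorem \ref{thmC} does not cover all r.e.\ multiplicative sets.
\end{rem}

\section{Background and Preliminaries}

We collect here the facts about computability, hyperbolic manifolds and framed links that will be needed. Homology has rational coefficients throughout.

\subsection{Mapping degrees and computability}

The following gives the necessity part of Theorem \ref{thmA}.

\begin{lem}[\cite{LoehUschold}]\label{l:re}
The set $D(M,N)$ is r.e.\ and contains $0$.
\end{lem}
\begin{proof}
Triangulate $M$ and $N$. Every map is homotopic to a simplicial map defined on an iterated barycentric subdivision of $M$. An algorithm can list these simplicial maps and compute their degrees. Constant maps have degree zero.
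\end{proof}

We fix a sequence $W_0,W_1,\dots$ of subsets of $\Z$ which contains every r.e.\ subset, and for which $\{(e,a) : a\in W_e\}$ is r.e. We also use Higman's theorem~\cite{Higman}: a finitely generated group with an r.e.\ set of defining relators embeds in a finitely presented group. For HNN extensions and Bass--Serre theory we refer to~\cite{LS,Serre}.

\subsection{Hyperbolic manifolds}

In every dimension at least three there is a hyperbolic manifold without orientation-reversing isometries. As observed by Weinberger, this follows from a theorem of Belolipetsky and Lubotzky~\cite{BL}; see~\cite{Muellner,NSTWW1}. We fix $n\geq4$ and such a manifold $B$ of dimension $n-1$. Let $\Pi=\pi_1(B)$, and let $B_0$ be the complement of an open ball in $B$. Centralisers of non-trivial elements of $\Pi$ are infinite cyclic.

\begin{lem}\label{l:B}
An endomorphism of $\Pi$ either sends $[B]\in H_{n-1}(\Pi)$ to zero, or is an automorphism fixing $[B]$.
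\end{lem}
\begin{proof}
Since $B$ has positive simplicial volume~\cite{Gromov:bounded}, a self-map of non-zero degree has degree $\pm1$, and is therefore surjective on $\Pi$. The group $\Pi$ is residually finite, hence Hopfian. So the map is a homotopy equivalence. By Mostow rigidity it is homotopic to an isometry, which has degree $1$.
\end{proof}

\subsection{Framed links}

A {\em framed link} in an $n$-manifold $X$ is a finite sequence of disjoint orientation-preserving embeddings $S^1\times D^{n-1}\longrightarrow X$. Their images are the {\em tubes}, and the complement of the open tubes is the {\em exterior}. As $n\geq4$, homotopic links are isotopic by general position. Each component has two homotopy classes of framings, because $\pi_1(\mathrm{SO}(n-1))=\Z/2$. The next lemma is standard.

\begin{lem}\label{l:framing}
Suppose that $w_2(X)$ is non-zero on some map $S^2\longrightarrow X$. Then two framed links whose corresponding cores are freely homotopic are isotopic as framed links.
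\end{lem}
\begin{proof}
It suffices to change the framing of one component. Drag a small arc of it to the sphere, across the sphere, and back. By general position this is an isotopy missing the other components. It sweeps out a torus on which $w_2(X)$ is non-zero, so the component returns with the other framing.
\end{proof}

\section{Conjugacy among the powers of a matrix (proof of Theorem \ref{thmE})}

\subsection{Rigidity of the element $b$}

We use the following properties of $\Lambda=\mathrm{SL}_3(\Z)$.
\begin{itemize}
\item Every action of $\Lambda$ on a tree without inversions fixes a vertex~\cite[I.6.6]{Serre}.
\item Non-trivial normal subgroups of $\Lambda$ have finite index~\cite{Margulis}, and injective endomorphisms of $\Lambda$ are surjective~\cite{Prasad}. Thus an endomorphism with infinite image is an automorphism.
\item Every automorphism is a conjugation by an element of $\mathrm{GL}_3(\Z)$, possibly composed with inverse transposition~\cite{HuaReiner}.
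\end{itemize}

\begin{lem}\label{l:b}
Let $\theta$ be an endomorphism of $\Lambda$ and let $p,q\neq0$. If $\theta(b^p)=b^q$, then $p=q$.
\end{lem}
\begin{proof}
Write $[\alpha,\beta,\gamma]=\exp(\alpha E_{12}+\beta E_{23}+\gamma E_{13})$, so that $b^p=[3p,6p,p]$. Inverse transposition, followed by conjugation with the antidiagonal permutation matrix, sends $[\alpha,\beta,\gamma]$ to $[-\beta,-\alpha,-\gamma]$. Since $\theta$ has infinite image, it is an automorphism. Hence some $w\in\mathrm{GL}_3(\Z)$ conjugates either $[3p,6p,p]$ or $[-6p,-3p,-p]$ to $[3q,6q,q]$.

Each of these matrices preserves only the standard full flag, so $w$ is upper triangular. Conjugation by $w$ therefore has the form
\[
[\alpha,\beta,\gamma]\longmapsto[\varepsilon\alpha,\varepsilon'\beta,\varepsilon\varepsilon'\gamma'],\qquad \varepsilon,\varepsilon'=\pm1,\quad \gamma'\in\gamma+\Z\alpha+\Z\beta.
\]
The second possibility would give $|q|=2|p|$ and $|p|=2|q|$, which is absurd. The first gives $\varepsilon=\varepsilon'$, $q=\varepsilon p$ and $q\equiv p \pmod{3p}$. So $q=p$.
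\end{proof}

\subsection{An infinitely presented solution}

Let $R$ be the multiple HNN extension
\[
R=\langle \Lambda,\ t_{u,v}\ (u,v\in\Z\setminus\{0\}) \mid t_{u,v}\,b^u\,t_{u,v}^{-1}=b^v \text{ whenever } u\approx v\rangle.
\]
It has a computable sequence of generators and an r.e.\ set of relators.

\begin{lem}\label{l:R}
Let $p,q\neq 0$. If a homomorphism $\Lambda\longrightarrow R$ sends $b^p$ to $b^q$, then $p\approx q$.
\end{lem}
\begin{proof}
The image of $\Lambda$ fixes a vertex of the Bass--Serre tree of $R$. Thus $b^q$ is conjugate in $R$ to $\theta(b^p)$, for some endomorphism $\theta$ of $\Lambda$. A conjugacy between two non-trivial elements of $\Lambda$ gives two vertices fixed by the same element. Following the geodesic between them, we obtain a finite chain in $\Lambda$ from $\theta(b^p)$ to $b^q$. Consecutive terms of the chain are either conjugate in $\Lambda$, or of the form $b^u,b^v$ with $u\approx v$.

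We claim that every term has the form $\theta'(b^{p'})$, with $\theta'$ an endomorphism of $\Lambda$ and $p'\approx p$. This property is preserved by conjugation in $\Lambda$. If $\theta'(b^{p'})=b^u$, then $u=p'$ by Lemma \ref{l:b}, so the property is also preserved by the second kind of step. Applying Lemma \ref{l:b} to the last term gives $q\approx p$.
\end{proof}

\subsection{Passing to a finite presentation}

Call an inclusion of groups $G_0\subset G_1$ {\em tight} if, for every homomorphism $\psi\colon\Lambda\longrightarrow G_1$ and every $\lambda\in\Lambda$ with $\psi(\lambda)\in G_0\setminus\{1\}$, there is a homomorphism $\psi'\colon\Lambda\longrightarrow G_0$ with $\psi'(\lambda)=\psi(\lambda)$. A composition of tight inclusions is tight.

\begin{lem}\label{l:tight}
Let $G_0$ be a retract of $J$, and let $G_1$ be an HNN extension of $J$. Suppose that some homomorphism defined on $J$ is trivial on $G_0$ and injective on both associated subgroups. Then $G_0\subset G_1$ is tight.
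\end{lem}
\begin{proof}
By the hypothesis, an element $g\in G_0\setminus\{1\}$ is not conjugate in $J$ into an associated subgroup. So the base vertex is the only vertex of the Bass--Serre tree fixed by $g$. If $g=\psi(\lambda)$, then a vertex fixed by $\psi(\Lambda)$ must be the base vertex, that is, $\psi(\Lambda)\subset J$. Now compose $\psi$ with the retraction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmE}]
We apply Lemma \ref{l:tight} to two classical constructions; cf.~\cite[IV.3, IV.7]{LS}.

Let $g_0=1,g_1,g_2,\dots$ be a computable list of generators of $R$, and let $F(x,y)$ be a free group. Put
\[
R_1=\langle R*F(x,y),\ s\mid s\,x^iyx^{-i}s^{-1}=g_i\,y^ixy^{-i},\ i\geq0\rangle.
\]
Both associated subgroups are free on the displayed elements and project injectively to $F(x,y)$. Hence $R\subset R_1$ is tight. The group $R_1$ is generated by $x,y,s$ and has an r.e.\ set of relators.

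Write $R_1=\Phi/\Theta$, with $\Phi$ free of finite rank and $\Theta$ r.e. By Higman's theorem, the HNN extension $\langle\Phi,t\mid twt^{-1}=w,\ w\in\Theta\rangle$ embeds in a finitely presented group $E$. Its subgroup $\Psi=\langle\Phi,t\Phi t^{-1}\rangle$ is the amalgam $\Phi*_\Theta t\Phi t^{-1}$. So there is a homomorphism $\pi\colon\Psi\longrightarrow R_1$ which is the quotient map on $\Phi$ and is trivial on $t\Phi t^{-1}$. Define
\[
K=\langle E\times R_1,\ \tau\mid \tau(w,1)\tau^{-1}=(w,\pi(w)),\ w\in\Psi\rangle.
\]
Both associated subgroups project injectively to $E$, so $R_1\subset K$ is tight.

To see that $K$ is finitely presented, let $x_i$ be the generators of $\Phi$ and $\bar x_i$ their images in $R_1$. Take the relations of $E$, the commutators of the $\bar x_i$ with the generators of $E$, and the relations
\[
\tau x_i\tau^{-1}=x_i\bar x_i,\qquad [\tau,tx_it^{-1}]=1.
\]
For $w\in\Theta$ they imply that $\tau w\tau^{-1}=w\bar w$, where $\bar w$ is the word $w$ in the $\bar x_i$, and that $\tau$ commutes with $twt^{-1}=w$. Thus they imply $\bar w=1$, and so they present $K$.

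The implication $(1)\Rightarrow(2)$ already holds in $R$, and $(2)\Rightarrow(3)$ is clear. Finally, $(3)\Rightarrow(1)$ follows from Lemma \ref{l:R}, because $R\subset K$ is tight.
\end{proof}

\section{Attaching products along curves (proof of Theorem \ref{thmD})}

Fix an r.e.\ congruence, and let $K$ be the group given by Theorem \ref{thmE}.

\subsection{The manifolds $N(\bq)$}

Let $Y$ be a connected sum of copies of $S^1\times S^{n-3}$, with enough summands to admit an epimorphism $\pi_1(Y)\longrightarrow K$. Its kernel is normally generated by finitely many elements. Let $P$ be obtained from $Y\times S^2$ by surgery on framed circles representing these elements, and on one more null-homotopic circle. We frame the last circle so that the surgery creates, as a connected summand, the non-trivial $S^{n-2}$-bundle over $S^2$.

Then $\pi_1(P)=K$, and Lemma \ref{l:framing} applies to $P$. The trace of the surgeries is a cobordism over the classifying space of $K$, and the map from $Y\times S^2$ to this space factors through $Y$. Hence $[P]$ maps to zero in $H_n(K)$.

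Given $\bq=(q_1,\dots,q_s)$, choose a framed link in $P$, disjoint from the surgery regions, whose tubes $T_1,\dots,T_s$ represent the elements $c_i=b^{q_i}$. Define $N(\bq)$ by replacing each $T_i=S^1\times D^{n-1}$ with a copy of $S^1\times B_0$, where $\partial B_0$ is identified with $\partial D^{n-1}$ preserving orientations. We call these copies the {\em pieces} of $N(\bq)$. By Lemma \ref{l:framing}, the result depends only on the conjugacy classes of the $c_i$.

By van Kampen's theorem, $G=\pi_1(N(\bq))$ is obtained from $K$ by amalgamating, for each $i$, a copy of $\langle c_i\rangle\times\Pi$ along $\langle c_i\rangle$. Killing the copies of $\Pi$ retracts $G$ onto $K$. The Mayer--Vietoris sequence gives
\[
H_n(G)=H_n(K)\oplus\Q\zeta_1\oplus\dots\oplus\Q\zeta_s,
\]
where $\zeta_i$ is the fundamental class $[S^1\times B]$ of $\langle c_i\rangle\times\Pi$. Collapsing the hypersurfaces $S^1\times S^{n-2}$ to circles shows that
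\begin{equation}\label{eq:class}
[N(\bq)]\longmapsto\zeta_1+\dots+\zeta_s\in H_n(G).
\end{equation}
This remains true after a connected sum with a simply connected manifold.

\subsection{Restrictions on the degree}

As in~\cite{KotschickLoeh,Neo}, we follow the fundamental class of a product into group homology and exploit the centre of its image.

\begin{lem}\label{l:piece}
Let $\chi\colon\Z\times\Pi\longrightarrow G$ be a homomorphism, and let $z$ be the image of the generator of $\Z$. Modulo $H_n(K)$, the class $\chi_*[S^1\times B]$ is either zero, or equal to $k\zeta_i$ for some $i$ and some integer $k\neq0$ such that $z$ is conjugate to $c_i^k$.
\end{lem}
\begin{proof}
Let $J$ be the image of $\chi$. Then $z$ is central in $J$. Consider the action of $J$ on the Bass--Serre tree of $G$, whose edge stabilisers are cyclic. If $z$ fixes no vertex, then $J$ acts by translations on the axis of $z$, with cyclic kernel. So $J$ has cohomological dimension at most two, and the class vanishes.

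Otherwise, $J$ acts on the subtree fixed by $z$. Let $v$ run over representatives of the orbits of vertices in this subtree, so that $z$ lies in each stabiliser $J_v$. Since $n-1\geq3$, we have $H_{n-1}(J)=\bigoplus_vH_{n-1}(J_v)$. Write $\chi_*[B]=\sum_v\beta_v$ accordingly. With $\mu\colon\Z\times J\longrightarrow J$ given by $\mu(m,g)=z^mg$, we have
\begin{equation}\label{eq:sum}
\chi_*[S^1\times B]=\sum_v\mu_*([S^1]\times\beta_v),
\end{equation}
and the term with index $v$ comes from $H_n(J_v)$.

Vertices in the orbit of $K$ contribute only to $H_n(K)$. For any other vertex, conjugate $J_v$ into the corresponding group $\langle c_i\rangle\times\Pi$, and let $\pi_v\colon J_v\longrightarrow\Pi$ be the projection. If $\pi_v(z)\neq1$, then $J_v$ embeds in $\Z^2$, and so $\beta_v=0$. Let $V$ be the set of the remaining representatives. For $v\in V$, the element $z$ is conjugated to a power $c_i^{k_v}$, and the term in (\ref{eq:sum}) equals $k_vd_v\zeta_i$, where $(\pi_v)_*\beta_v=d_v[B]$.

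It remains to show that at most one $d_v$ is non-zero, and that such a $d_v$ equals $1$. Each $\pi_v$ kills the stabilisers of the edges at $v$. So the maps $\pi_v$, $v\in V$, define an epimorphism
\[
\rho\colon J\longrightarrow \mathop{\ast}_{v\in V}\pi_v(J_v)
\]
which kills all other vertex groups and all stable letters. As $\rho(z)=1$, the restriction $\rho\circ\chi|_\Pi$ is still surjective. Composing it with the projection to the factor $\pi_v(J_v)\subset\Pi$ gives an endomorphism of $\Pi$ which sends $[B]$ to $d_v[B]$. If $d_v\neq0$, then $d_v=1$ and this endomorphism is injective, by Lemma \ref{l:B}. The other free factors must then be trivial, so $d_w=0$ for all $w\neq v$.
\end{proof}

\begin{prop}\label{p:upper}
If $S$ is a simply connected $n$-manifold, then $D(N(\bp)\#S,N(\bq))\subset\Delta(\bp,\bq)$.
\end{prop}
\begin{proof}
Let $f$ be a map of degree $d$, and let $\varphi=\pi_1(f)$. Denote by $\chi_j$ the restriction of $\varphi$ to the group $\langle b^{p_j}\rangle\times\Pi$ of the $j$-th piece. Applying (\ref{eq:class}) to both manifolds gives
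\[
d(\zeta_1+\dots+\zeta_s)=\sum_{j=1}^r(\chi_j)_*[S^1\times B].
\]
Let $I_i$ be the set of those $j$ whose term is, modulo $H_n(K)$, a non-zero multiple $k_j\zeta_i$. By Lemma \ref{l:piece}, we have $\sum_{j\in I_i}k_j=d$, the sets $I_i$ are disjoint, and $\varphi(b^{p_j})$ is conjugate in $G$ to $b^{k_jq_i}$ for $j\in I_i$.

Restrict $\varphi$ to the subgroup $\Lambda$ of the domain group, conjugate, and compose with the retraction $G\longrightarrow K$. The result is a homomorphism $\Lambda\longrightarrow K$ sending $b^{p_j}$ to $b^{k_jq_i}$. Theorem \ref{thmE} gives $p_j\approx k_jq_i$.
\end{proof}

\subsection{Power maps}

For $k\neq0$, define a self-map of $S^2=\C\cup\{\infty\}$ by $\sigma_k(re^{i\theta})=re^{ik\theta}$. We regard $D^{n-1}$ as $D^{n-3}\times D^2$, the unit ball of a norm $\|\cdot\|$ on $\R^{n-3}\times\C$, and put $\hat\sigma_k(u,z)=(u,\sigma_k(z))$.

\begin{lem}\label{l:power}
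For each framed link in $Y\times S^2$ there is a simply connected $n$-manifold $S$ with the following property. For every $k\neq0$ there is a map
\[
(Y\times S^2)\#S\longrightarrow Y\times S^2
\]
which equals $\id\times\hat\sigma_k$ on each tube and sends the exterior into the exterior. If $n\geq5$, or if $k$ is odd, then the summand $S$ can be omitted.
\end{lem}
\begin{proof}
We are free to isotope the framed link. Suppose first that $n\geq5$. Then the cores can be placed in $Y\times\{0\}$. Since $\pi_1(\mathrm{SO}(n-3))\longrightarrow\pi_1(\mathrm{SO}(n-1))$ is surjective, each tube can be taken to be the product of a tube in $Y$ with a round disc about $0\in S^2$. The map $\id_Y\times\sigma_k$ has the required properties.

Now let $n=4$. Represent the cores by immersed curves in the surface $Y$ with transverse double points, and thicken them to product tubes as before. Near each double point choose a box
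\[
\Omega=[-1,1]^2\times\{|z|\leq1\}
\]
in which the two branches are the coordinate axes. We separate the two thin tubes in $\Omega$ by translating the one along the $x$-axis by $z\mapsto z+\lambda(x)$, where $\lambda$ is a real bump function with values in $[0,\frac12]$. This gives a framed link. Adding a kink to a curve changes the class of its framing, so we can arrange that this framed link is isotopic to the given one.

Use $\id_Y\times\sigma_k$ outside the boxes and $\id\times\hat\sigma_k$ on the tubes. Let $C$ be the exterior of the two tubes in a box $\Omega$. We have defined a map $g\colon\partial C\longrightarrow C$, and we need to extend it. Being the exterior of two arcs in a $4$-ball, $C$ is the boundary connected sum of two copies of $S^2\times D^2$. Thus $C\simeq S^2\vee S^2$, and up to homotopy $C$ is built from $\partial C$ with two $2$-cells and one $4$-cell. The map $g$ extends over the $2$-cells, which leaves an obstruction in $\pi_3(C)$.

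Let $\iota_1,\iota_2\in\pi_2(C)$ be the meridians of the tubes and let $\eta$ be the Hopf map. The group $\pi_3(C)$ is generated by the three classes $\alpha\circ\eta$ with $\alpha\in\{\iota_1,\iota_2,\iota_1+\iota_2\}$, and $(m\alpha)\circ\eta=m^2(\alpha\circ\eta)$. A punctured $\C P^2$ admits a map to $C$ whose boundary represents any prescribed class $\alpha'\circ\eta$, with $\alpha'\in\pi_2(C)$. Every integer is, up to sign, a sum of four squares. Hence every element of $\pi_3(C)$ is represented by the boundary of a map from the punctured manifold
\[
S_0=12\,\C P^2\,\#\,12\,\overline{\C P^2}.
\]
So $g$ extends to a map $C\#S_0\longrightarrow C$. Let $S$ be the connected sum of one copy of $S_0$ for each double point. It does not depend on $k$.

Finally, suppose that $k$ is odd. Complex conjugation in the coordinate $z$ is an orientation-reversing involution $\kappa$ of $C$ which commutes with $g$. Its fixed set $C^\kappa$ cuts $C$ into two $4$-balls. As $\sigma_k$ is the identity on the real axis, $g$ extends by the identity over $C^\kappa$. The obstructions on the two balls are $o$ and $-\kappa_*o$, for some $o\in\pi_3(C)$. Now $\kappa$ acts by $-1$ on $\pi_2(C)$, and hence trivially on $\pi_3(C)$. Therefore the obstruction class in $H^4(C,\partial C;\pi_3(C))\cong\pi_3(C)$ is $o-o=0$, and $g$ extends over $C$ itself.
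\end{proof}

\subsection{Construction of the maps}

Apply Lemma \ref{l:power} to the framed link formed by the surgery circles and $T_1,\dots,T_s$, and let $S(\bq)$ be the resulting manifold. On the boundary of a surgery tube, $\id\times\hat\sigma_d$ extends to a self-map of $D^2\times S^{n-2}$. So for every $d\neq0$ we obtain a map
\begin{equation}\label{eq:fd}
f_d\colon P\#S(\bq)\longrightarrow P
\end{equation}
which equals $\id\times\hat\sigma_d$ on each $T_i$ and preserves the exterior of these tubes. The summand $S(\bq)$ is not needed if $n\geq5$ or $d$ is odd.

\begin{proof}[Proof of Theorem \ref{thmD}]
By Proposition \ref{p:upper}, it remains to realise a non-zero $d\in\Delta(\bp,\bq)$. Let $I_i$ and $k_j$ be as in Definition \ref{d:congruence}. Pinching $S^1\times B_0$ to $S^1\times D^{n-1}$ removes a piece by a map of degree one. We may therefore assume that every $j$ belongs to some $I_i$.

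We keep $f_d$ on the exterior of the $T_i$ and change the domain inside each $T_i$. Use coordinates $(\theta,u,z)$ on $T_i=S^1\times D^{n-3}\times D^2$. Choose distinct points $z_j$ with $|z_j|<\frac12$, for $j\in I_i$, and a small $\epsilon>0$. Let
\[
w_j=(z-z_j)^{|k_j|}-\epsilon e^{\sqrt{-1}\,\theta}\quad\text{if }k_j>0,
\]
and let $w_j$ be the complex conjugate of this expression if $k_j<0$. Define
\[
h\colon T_i\longrightarrow\R^{n-3}\times\C,\qquad h=\Bigl(u,\ \prod_{j\in I_i}w_j\Bigr).
\]
The zero set of $h$ consists of disjoint circles $\gamma_j$, and $\gamma_j$ covers the core of $T_i$ with $|k_j|$ sheets. Along $\gamma_j$, the derivative of $h$ in the variables $(u,z)$ is invertible, and its determinant has the sign of $k_j$.

For small $\delta>0$, let $U_j$ be the component of $\{\|h\|\leq\delta\}$ containing $\gamma_j$. The map $(\theta,h/\delta)\colon U_j\longrightarrow S^1\times D^{n-1}$ is a connected $|k_j|$-fold covering, which preserves orientation exactly when $k_j>0$. So there is an orientation-preserving identification $U_j=S^1\times D^{n-1}$ in which this map is $(\vartheta,v)\mapsto(k_j\vartheta,v)$.

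The tubes $U_j$, for all $i$ and $j\in I_i$, form a framed link in $P$. The core of $U_j$ represents $b^{k_jq_i}$, which is conjugate to $b^{p_j}$ by Theorem \ref{thmE}. By Lemma \ref{l:framing}, replacing each $U_j$ with $S^1\times B_0$ turns $P\#S(\bq)$ into $N(\bp)\#S(\bq)$. The diffeomorphism type of this manifold does not depend on $d$ or on the $k_j$.

Map the new piece with index $j\in I_i$ to the $i$-th piece of $N(\bq)$ by $(\vartheta,x)\mapsto(k_j\vartheta,x)$. Map the rest of $T_i$ to the boundary $S^1\times S^{n-2}$ of that piece by $(\theta,h/\|h\|)$. These maps agree on $\partial U_j$. Shrinking $\epsilon$ and the $z_j$ to zero creates no zeros of $h$ on $\partial T_i$. Since $\sum_{j\in I_i}k_j=d$, it deforms the second coordinate of $h$ to a non-negative multiple of $\sigma_d(z)$, which vanishes only at $z=0$. Thus $(\theta,h/\|h\|)$ is homotopic on $\partial T_i$ to $\id\times\hat\sigma_d$. After a homotopy in a collar of $\partial T_i$, it agrees there with $f_d$.

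We have constructed a map $N(\bp)\#S(\bq)\longrightarrow N(\bq)$. The preimage of the interior of the $i$-th piece consists of the interiors of the pieces with $j\in I_i$, so the degree is $\sum_{j\in I_i}k_j=d$. The summand $S(\bq)$ was used only in (\ref{eq:fd}), which proves the last assertion of the theorem.
\end{proof}

\section{Realisation of sets of degrees (proof of Theorem \ref{thmA})}

One piece on each side does not suffice for Theorem \ref{thmA}. Indeed, if $p\approx kq$, $p\approx k'q$ and $p\approx kmq$, then also $p\approx k'mq$. We avoid this constraint by using numbers none of which divides another, and recover arbitrary sets through sums and intersections. These two operations were used for finite sets in~\cite{NWW,CMV}.

Fix a computable bijection $m\mapsto(e_m,a_m,i_m)$ from the positive integers to $\N\times(\Z\setminus\{0\})\times\{1,2\}$.

\begin{lem}\label{l:numbers}
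There is a computable sequence of integers $L_m\geq100$ such that the numbers
\[
x_m^+=L_m+a_m,\qquad x_m^-=-L_m
\]
have the following properties:
\begin{itemize}
\item[(1)] $L_m\geq4|a_m|$, and $L_m\geq4(|a_m|+|x_l^\pm|)$ for all $l<m$;
\item[(2)] none of them is divisible by $17$, $19$, $23$, or by another of them.
\end{itemize}
\end{lem}
\begin{proof}
Suppose that $L_l$ has been chosen for $l<m$. We require $L_m$ to avoid two residue classes modulo each of $17$, $19$, $23$ and each $x_l^\pm$. By (1) we have $|x_l^\pm|\geq75\cdot4^{l-1}$. The excluded integers thus have density at most
\[
2\Bigl(\frac1{17}+\frac1{19}+\frac1{23}\Bigr)+\sum_{l\geq1}\frac{4}{75\cdot4^{l-1}}<1.
\]
Let $L_m\geq100$ be the least integer which is not excluded and satisfies (1). The two new numbers are larger in absolute value than the earlier ones. Neither divides the other, since $|x_m^+/x_m^-|$ lies in $[\frac34,\frac54]$ and is not $1$.
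\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Necessity is Lemma \ref{l:re}. For sufficiency, put $q_1=19$ and $q_2=23$. For $e\in\N$ and $i=1,2$, choose computably numbers $p_{e,i}^+$ and $p_{e,i}^-$ of the form $17\ell$, where the $\ell$ are distinct primes greater than $23$. Let $\approx$ be the smallest congruence such that
\begin{equation}\label{eq:generators}
p_{e_m,i_m}^+\approx x_m^+q_{i_m}\quad\text{and}\quad p_{e_m,i_m}^-\approx x_m^-q_{i_m}\qquad\text{whenever } a_m\in W_{e_m}.
\end{equation}
It is the equivalence relation generated by the non-zero integer multiples of these pairs, and so it is r.e.

By Lemma \ref{l:numbers}(2), none of the numbers $p_{e,i}^\pm$ and $x_m^\pm q_{i_m}$ divides another. Hence the only generating pairs that involve one of these numbers are the pairs (\ref{eq:generators}) themselves. It follows that the class of $p_{e,i}^\pm$ consists of $p_{e,i}^\pm$ and the elements of $q_iX_{e,i}^\pm$, where
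\[
X_{e,i}^\pm=\{x_m^\pm : e_m=e,\ i_m=i,\ a_m\in W_e\}.
\]
The number $p_{e,i}^\pm$ is divisible by neither $q_1$ nor $q_2$, and the elements of $q_iX_{e,i}^\pm$ are not divisible by $q_{3-i}$. So for $\bq=(q_1,q_2)$ and $\bp_e=(p_{e,1}^+,p_{e,1}^-,p_{e,2}^+,p_{e,2}^-)$ we obtain
\[
\Delta(\bp_e,\bq)=Z_1\cap Z_2,\qquad Z_i=(X_{e,i}^+\cup\{0\})+(X_{e,i}^-\cup\{0\}).
\]

Since $x_m^++x_m^-=a_m$, both $Z_1$ and $Z_2$ contain $W_e\cup\{0\}$. Any other element of $Z_i$ has the form $x_m^\pm$ or $x_m^\pm+x_l^\mp$, with $l<m$ and $i_m=i$. By Lemma \ref{l:numbers}(1), its absolute value lies in $[\frac34L_m,\frac54L_m]$. These intervals are pairwise disjoint, so such an element cannot belong to both $Z_1$ and $Z_2$. Theorem \ref{thmD} now gives
\[
D\bigl(N(\bp_e)\#S(\bq),\,N(\bq)\bigr)=W_e\cup\{0\}.
\]
Every r.e.\ set is one of the $W_e$, and the target $N(\bq)$ does not depend on $e$.
\end{proof}

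\section{The domination order and self-maps (proofs of Theorems \ref{thmB} and \ref{thmC})}

For sequences of length one, Definition \ref{d:congruence} reads $\Delta(p,q)=\{0\}\cup\{k\neq0 : p\approx kq\}$.

\begin{proof}[Proof of Theorem \ref{thmB}]
Choose computably distinct odd primes $p_i$ and $p_{ij}$, for $i,j\in\N$. Let $\approx$ be the smallest congruence such that $p_i\approx p_{ij}p_j$ whenever $i\succeq j$. It is r.e. Put $N_i=N(p_i)$. If $i\succeq j$, then Theorem \ref{thmD} gives a map $N_i\longrightarrow N_j$ of odd degree $p_{ij}$.

For the converse, let $\Sigma_i$ be the set of non-zero integers whose prime factors all have the form $p_l$ or $p_{lm}$ with $i\succeq l$. The relation $\approx$ is generated by the pairs $(p_lt,\ p_{lm}p_mt)$, with $l\succeq m$ and $t\neq0$. If either member of such a pair lies in $\Sigma_i$, then $t\in\Sigma_i$ and $i\succeq l$. Thus $i\succeq m$ as well, and both members lie in $\Sigma_i$. So $\Sigma_i$ contains the class of $p_i$. If $N_i\geq N_j$, then $p_i\approx kp_j$ for some $k\neq0$, by Theorem \ref{thmD}. Hence $kp_j\in\Sigma_i$, which means that $i\succeq j$.

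Finally, a countable partially ordered set embeds in the countable Boolean algebra generated by its principal down-sets. Every countable Boolean algebra embeds in the algebra of closed and open subsets of the Cantor set, whose order is decidable. Applying the first part to this order proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Declare $u\approx v$ if $u/v\in U$. This is an r.e.\ congruence, and $\Delta(1,1)=\{0\}\cup(U\cap\Z)$. If $n=4$, then all non-zero elements of this set are odd. By Theorem \ref{thmD}, the manifold $N=N(1)$ has the required set of self-mapping degrees.
\end{proof}

\end{document}
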